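# Tight lower bounds for computing nonnegative rank

Claude

*Autonomous unpublished manuscript*

## Abstract

Whether an $N\times N$ matrix has nonnegative rank at most $r$ can be decided in time $(2^rN)^{O(r^2)}$ (Moitra), and also in time $2^{O(Nr)}$. The best known lower bound under the Exponential Time Hypothesis (ETH) excludes only time $N^{o(r)}$ (Arora, Ge, Kannan and Moitra). We close this gap. Under ETH, for $r$ ranging from a large constant to $N/2$, the complexity is
$$2^{\Theta(\min\{Nr,\ r^3+r^2\log N\})},$$
up to factors polynomial in the input length. In particular, there is no $f(r)N^{o(r^2)}$-time algorithm, even for matrices of ordinary rank $r$ with entries given in unary. The factor $2^{O(r^3)}$ in Moitra's bound is also necessary, and computing the nonnegative rank requires time $2^{\Omega(N^2)}$.

## 1. Introduction

The *nonnegative rank* $\operatorname{rk}_+(M)$ is the least $r$ such that $M=WH$ for nonnegative real matrices $W,H$ of inner dimension $r$. We study the problem of deciding whether $\operatorname{rk}_+(M)\le r$ for an $N\times N$ matrix with $L$-bit integer entries. Following Vavasis [14], we call the special case $\operatorname{rank}M=r$ *Exact NMF*.

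### Previous results

**Upper bounds.** Cohen and Rothblum [4] expressed the problem as a polynomial system in $2Nr$ variables. It can be written as the single equation
$$\sum_{i,j}\Big(M_{ij}-\sum_k w_{ik}^2h_{kj}^2\Big)^2=0.$$
Renegar's algorithm [12] decides $p$ polynomial constraints of degree $d$ in $n$ variables in time $(pd)^{O(n)}\operatorname{poly}(L)$. This gives time $2^{O(Nr)}\operatorname{poly}(L)$.

Arora, Ge, Kannan and Moitra [1] gave the first algorithm that is polynomial for every fixed $r$. They also solved Exact NMF in time $N^{O(r^2)}\operatorname{poly}(L)$. Moitra [11] solved the general problem in time $(r4^{r+1}N^2)^{O(r^2)}\operatorname{poly}(L)$. His bound is usually abbreviated to $N^{O(r^2)}$, which is equivalent when $r=O(\log N)$.

Together, these algorithms give time $2^{O(E(N,r))}\operatorname{poly}(L)$, where
$$E(N,r)=\min\{Nr,\ r^3+r^2\log N\}.$$

**Lower bounds.** Vavasis [14] proved that Exact NMF is NP-hard, and Shitov [13] proved that the general problem is $\exists\mathbb R$-complete. To my knowledge, the best known lower bound in terms of $N$ and $r$ is that of [1]: under ETH, neither problem has an $N^{o(r)}$-time algorithm. This leaves open whether the exponent of $N$ is linear or quadratic in $r$. Dobbins, Holmsen and Miltzow [7] ask for tight parameterized bounds for the closely related nested polytope problem.

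### New results

A *formula* will mean a CNF formula with at most three literals per clause in which each variable occurs in at most three clauses. The following two reductions are unconditional. In both, $\kappa>0$ and $r_0$ are absolute constants.

**Theorem 1.** Given $N,r$ with $r_0\le r\le N/2$ and a formula with at most $\kappa E(N,r)$ clauses, one can construct in time $N^{O(1)}$ a nonnegative integer $N\times N$ matrix $M$ such that $\operatorname{rk}_+(M)\le r$ if and only if the formula is satisfiable.

**Theorem 2.** Given $N,r$ with $r_0\le r\le N^{1/4}$ and a formula with at most $\kappa r^2\log N$ clauses, one can construct such a matrix in time $N^{O(1)}$ with, in addition, $\operatorname{rank}M=r$ and all entries at most $N^{O(1)}$.

They imply that the known algorithms are optimal up to the constant in the exponent.

**Corollary 3.** Assume ETH. There is $\delta>0$ such that for every $c\ge1$ there is $r_1$ with the following property. Let $r=r(N)$ be computable in time $O(N^c)$, with $r_1\le r(N)\le N/2$ and $r(N+1)\le2r(N)$ for all large $N$.

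1. No algorithm decides $\operatorname{rk}_+(M)\le r(N)$ in time $O(2^{\delta E(N,r)}(NL)^c)$.
2. If $r(N)\le N^{1/4}$ for all large $N$, no algorithm solves Exact NMF of rank $r(N)$ in time $O(N^{\delta r^2}(NL)^c)$, even when the entries are at most $N^{O(1)}$.

Thus the complexity under ETH has three regimes.

| Range of $r$ | Complexity |
|---|---|
| large constant $\le r\le\log N$ | $N^{\Theta(r^2)}$ |
| $\log N\le r\le\sqrt N$ | $2^{\Theta(r^3)}$ |
| $\sqrt N\le r\le N/2$ | $2^{\Theta(Nr)}$ |

Taking $r$ to be a large constant, $\lfloor\sqrt N\rfloor$, and $\lfloor N/2\rfloor$ gives three consequences of ETH.

- Exact NMF has no $f(r)N^{o(r^2)}$-time algorithm for any function $f$, even with unary input.
- Nonnegative rank has no $2^{o(r^3)}N^{O(r^2)}\operatorname{poly}(L)$-time algorithm. So the abbreviated bound $N^{O(r^2)}$ cannot hold uniformly in $r$, although it does for Exact NMF.
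- Nonnegative rank cannot be computed in time $2^{o(N^2)}\operatorname{poly}(L)$.

Exact NMF is equivalent to deciding whether a simplex fits between the convex hull of $N$ points and an intersection of $N$ halfspaces in dimension $d=r-1$ [14]. The optimal exponent for this case of the nested polytope problem is therefore $\Theta(d^2)$.

### Method

We build on the *scaffolding* argument that Giannopoulos, Knauer, Rote and Werner [8, §3] used for stabbing balls with a line, following a technique of Cabello et al. [3]. They view space as a product of planes. In each plane, the constraints imply a quadratic inequality that is tight at only finitely many points. One global inequality in the opposite direction forces tightness in every plane, so each plane stores a discrete label. Further constraints exclude unwanted pairs of labels.

This stores $\Theta(d)$ labels in a vector of dimension $d$. We extend it in two ways.

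In Section 3 we place $\Theta(r^2)$ planes inside a factorization. The matrix product supplies the opposing inequalities. Only labels in a common row or column can interact, but this suffices to encode a formula with constant-factor loss.

In Section 4 we use factorizations whose inner dimension exceeds the ordinary rank. Each column of $M$ then carries its own linear program with $\Theta(r)$ variables. Such a program can describe a scaffold with $2^{\Theta(r)}$ tight points, so a constant number of columns stores $\Theta(r)$ bits.

## 2. Conventions

Matrix inequalities and maxima are entrywise. We write $\mathbf 1$ and $J$ for all-ones vectors and matrices of the size required by context. Logarithms are binary. If $M$ has a negative entry, we set $\operatorname{rk}_+(M)=\infty$. Such matrices are removed in Section 5.

The *terms* of a factorization $WH$ are the products of a column of $W$ with the corresponding row of $H$. To *normalize* a factorization is to reorder its terms and to rescale these columns and rows by reciprocal positive numbers.

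By the sparsification lemma [9] and the usual replacement of a variable by a cycle of copies, ETH implies the following. There is $\eta>0$ such that satisfiability of formulas with $m$ clauses cannot be decided in time $O(2^{\eta m})$.

## 3. The quadratic exponent

### 3.1 From row and column constraints to Exact NMF

We begin with a standard fooling-set argument.

**Lemma 4.** Let $U=WH$, where all three matrices are nonnegative and $r\times r$, and $U$ is upper triangular with unit diagonal. After normalization, $W$ and $H$ have unit diagonals and vanish wherever $U$ does.

*Proof.* For each $i$, choose a term that is positive at $(i,i)$. A term chosen for both $i<j$ would be positive at $(j,i)$, which is impossible. So we may normalize to have $W_{ii}=1$ and $H_{ii}>0$. The inequalities $U_{ij}\ge W_{ij}H_{jj}$ and $U_{ij}\ge W_{ii}H_{ij}$ give the claim about zeros. Both factors are therefore upper triangular, and $H_{ii}=U_{ii}=1$. ∎

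A *line* of a matrix is a row or a column. A *line system of order $d$* has unknowns $X,Y\in\mathbb R^{d\times d}$ and two kinds of constraints:

- a list of non-strict linear inequalities, each involving only one line of $X$ or one line of $Y$;
- the inequalities $(XY)_{ii}\ge0$ for $i=1,\dots,d$.

For an integer $K\ge1$, the system is *$K$-bounded* if its coefficients and right-hand sides are integers in $[-K,K]$, and it is either infeasible or has a solution with entries in $[-K,K]$.

**Lemma 5.** From a $K$-bounded line system of order $d$ with $p$ linear inequalities, one can construct in polynomial time an integer matrix $M$ of rank $r=3d+6$ such that $\operatorname{rk}_+(M)\le r$ if and only if the system is feasible. The matrix has at most $p+O(d)$ rows and columns, and its entries have absolute value $(2dK)^{O(1)}$.

*Proof.* Put $n=d+2$ and $\Lambda=d^2K$. Call a matrix *balanced* if all its row and column sums are zero.

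**Step 1: balanced unknowns.** Define the $d\times n$ matrices $R=[I,-\mathbf1,0]$ and $S=[I,0,-\mathbf1]$. Let $X,Y$ be a solution with entries in $[-K,K]$. Then $R^TXR$ and $S^TYS$ are balanced, have entries in $[-\Lambda,\Lambda]$, and have $X$ and $Y$ as their top-left blocks. Column $n$ of the first matrix and row $n-1$ of the second vanish.

For any two $n\times n$ matrices in which these two lines vanish, the top-left $d\times d$ block of the product is the product of the top-left blocks. Hence the system is feasible if and only if there are balanced $X,Y\in[-\Lambda,\Lambda]^{n\times n}$ satisfying:

- the original $p$ inequalities;
- $4n$ inequalities making those two lines vanish;
- $XY\ge C$, where $C_{ii}=0$ for $i\le d$ and all other entries of $C$ equal $-n\Lambda^2$.

**Step 2: nonnegative coefficients.** Write each column inequality with "$\ge$" and each row inequality with "$\le$". Add $K$ to all its $n$ coefficients. This makes them nonnegative and has no effect on balanced matrices.

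Next, impose each resulting coefficient vector $a$ on all parallel lines of the same matrix. On these other lines use the vacuous right-hand side $-\Lambda a^T\mathbf1$ for columns, or $\Lambda a^T\mathbf1$ for rows. Finally, add the inequalities
$$\mathbf1^TX\ge0,\qquad \mathbf1^TY\ge0,\qquad X\mathbf1\le0,\qquad Y\mathbf1\le0.$$
These four conditions are equivalent to balancedness, because the row sums and column sums have the same total.

The linear constraints now have the form
$$A_1X\ge B_1,\quad A_2Y\ge B_2,\quad XA_3\le B_3,\quad YA_4\le B_4, \tag{1}$$
with all $A_i\ge0$. The original system is feasible if and only if (1) and $XY\ge C$ have a solution with entries in $[-\Lambda,\Lambda]$.

**Step 3: the matrix.** Let $\theta$ be $2n\Lambda$ times the largest absolute value of an entry of $\Lambda A_1J+B_1$ or $B_4-\Lambda JA_4$. Define
$$U=\begin{pmatrix}I&2\Lambda J&n\Lambda^2J-C\\0&I&2\Lambda J\\0&0&I\end{pmatrix},\qquad
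P=\begin{pmatrix}B_3-\Lambda JA_3&\theta J\\A_3&B_4-\Lambda JA_4\\0&A_4\end{pmatrix},$$
$$Q=\begin{pmatrix}A_1&-\Lambda A_1J-B_1&\theta J\\0&A_2&-\Lambda A_2J-B_2\end{pmatrix},\qquad
M=\begin{pmatrix}U&UP\\QU&QUP\end{pmatrix}.$$
The matrix $U$ is invertible, so $\operatorname{rank}M=3n=r$. The bounds on the size and entries of $M$ follow from the construction.

Since $U$ is invertible, the factorizations of $M$ of inner dimension $r$ are exactly
$$M=\begin{pmatrix}W_0\\QW_0\end{pmatrix}\begin{pmatrix}H_0&H_0P\end{pmatrix},\qquad W_0H_0=U.$$
By Lemma 4, the nonnegative factorizations of $U$ are, up to normalization, exactly
$$W_0=\begin{pmatrix}I&\Lambda J+X&Z\\0&I&\Lambda J+Y\\0&0&I\end{pmatrix},\qquad
H_0=\begin{pmatrix}I&\Lambda J-X&Z'\\0&I&\Lambda J-Y\\0&0&I\end{pmatrix},$$
where $X,Y$ have entries in $[-\Lambda,\Lambda]$, $Z,Z'\ge0$, and
$$Z+Z'+(\Lambda J+X)(\Lambda J-Y)=n\Lambda^2J-C. \tag{2}$$
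Multiplying out gives
$$QW_0=\begin{pmatrix}A_1&A_1X-B_1&\Delta\\0&A_2&A_2Y-B_2\end{pmatrix},\qquad
H_0P=\begin{pmatrix}B_3-XA_3&\Delta'\\A_3&B_4-YA_4\\0&A_4\end{pmatrix},$$
where
$$\Delta=\theta J+A_1Z-(\Lambda A_1J+B_1)(\Lambda J+Y),$$
$$\Delta'=\theta J+Z'A_4+(\Lambda J-X)(B_4-\Lambda JA_4).$$
Both $\Delta$ and $\Delta'$ are nonnegative by the choice of $\theta$. So $QW_0$ and $H_0P$ are nonnegative exactly when (1) holds.

In that case $XJ=JY=0$, and (2) becomes $Z+Z'=XY-C$. Nonnegative $Z,Z'$ with this sum exist exactly when $XY\ge C$. ∎

### 3.2 A grid of scaffolds

**Proposition 6.** Given integers $s,\ell\ge1$ and a formula with at most $s^2\ell$ clauses, one can construct in time $(s2^\ell)^{O(1)}$ an integer matrix $M$ of rank $9s+6$ such that $\operatorname{rk}_+(M)\le9s+6$ if and only if the formula is satisfiable. The matrix has $O(s^32^{36\ell})$ rows and columns, and its entries have absolute value $(s2^\ell)^{O(1)}$.

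*Proof.* **Step 1: arranging the formula in a grid.** We use a grouping argument of a kind familiar from ETH lower bounds, for example [6]. Split the clauses into $s$ groups of at most $s\ell$ clauses each. We colour the variables with $s$ colours so that every set
$$V_{ij}=\{\text{variables of colour }j\text{ that occur in group }i\}$$
has at most $9\ell$ elements.

This can be done greedily. A variable that is about to be coloured occurs in at most three groups. Each of them contains fewer than $3s\ell$ coloured variables, so fewer than $s/3$ colours are full in it. Some colour is therefore available in all of these groups.

Put $q=2^{9\ell}$. A *label* $u\in\{0,\dots,q-1\}$ for the cell $(i,j)$ specifies an assignment to $V_{ij}$ through its lowest $|V_{ij}|$ bits. A *forbidden pattern* is one of the following:

- two cells of one column, with labels that disagree on a common variable;
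- for a clause in group $i$, the at most three cells of row $i$ containing its variables, with labels that falsify it.

There are at most $s^3q^2+s^2\ell q^3\le2s^3q^4$ forbidden patterns. Each variable appears in only one column. Hence the formula is satisfiable if and only if some labelling of the grid avoids all forbidden patterns.

**Step 2: the scaffold.** Let $\Pi\subset\mathbb R^2$ be defined by
$$0\le x\le q-1,\qquad z\ge(2u+1)x-u(u+1)\quad(u=0,\dots,q-2).$$
The inequality indexed by $u$ says that $z-x^2\ge(x-u)(u+1-x)$. Thus $z\ge x^2$ on $\Pi$, and the points of $\Pi$ with equality are exactly $(u,u^2)$ for $u=0,\dots,q-1$.

We build a line system of order $3s$. Fixing individual entries restricts its unknowns to the form
$$X=\begin{pmatrix}x&z&J\\z'&z''&0\\0&0&0\end{pmatrix},\qquad
Y=\begin{pmatrix}2y^T&0&0\\-J&0&0\\-w^T&0&0\end{pmatrix},$$
where $x,y,z,z',z'',w$ are $s\times s$ matrices. For every cell $(i,j)$, impose:

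- $(x_{ij},z_{ij})\in\Pi$, which involves row $i$ of $X$;
- $(y_{ij},w_{ij})\in\Pi$, which involves column $i$ of $Y$ (multiply by 2 to get integer coefficients);
- $z_{ij}=z''_{ij}$, which involves column $s+j$ of $X$;
- $z'_{ij}=z''_{ij}$, which involves row $s+i$ of $X$.

For $i>s$ we have $(XY)_{ii}=0$. For $i\le s$,
$$(XY)_{ii}=\sum_j(2x_{ij}y_{ij}-z_{ij}-w_{ij})
=-\sum_j\big[(x_{ij}-y_{ij})^2+(z_{ij}-x_{ij}^2)+(w_{ij}-y_{ij}^2)\big].$$
All three summands in the bracket are nonnegative. So the constraints $(XY)_{ii}\ge0$ hold exactly when, in every cell, $x_{ij}=y_{ij}$ is a label and $z_{ij}=w_{ij}=x_{ij}^2$. The solutions so far correspond bijectively to labellings of the grid.

**Step 3: excluding patterns.** For a forbidden pattern in a row, with labels $u_\omega$ at cells $\omega$, add the inequality
$$\sum_\omega(z_\omega-2u_\omega x_\omega+u_\omega^2)\ge1.$$
For a pattern in a column, add the same inequality with $z'$ in place of $z$. In both cases it involves only one line of $X$. On a labelling, its left side equals $\sum_\omega(x_\omega-u_\omega)^2$, so it excludes exactly that pattern.

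The resulting system is $O(q^2)$-bounded and has $O(s^3q^4)$ inequalities. It is feasible exactly when the formula is satisfiable. Apply Lemma 5 with $d=3s$. ∎

## 4. The cubic exponent

### 4.1 A linear program in every column

Let $\Gamma$ be the $9\times6$ edge–vertex incidence matrix of $K_{3,3}$, with sides $\{1,2,3\}$ and $\{4,5,6\}$. It has rank 5. Put $G=\Gamma\otimes I_b$, the incidence matrix of $b$ disjoint copies of $K_{3,3}$.

**Lemma 7.** Every nonnegative factorization of $G$ has at least $6b$ nonzero terms. The only one of inner dimension $6b$, up to normalization, is $G\cdot I$.

*Proof.* Distinct edges share at most one endpoint. So a term whose support meets two columns is supported in one row.

Let $S$ be the set of vertices $v$ for which no nonzero term is supported in column $v$ alone. Every edge incident with $S$ needs its own term meeting two columns. The graph is 3-regular, so there are at least $3|S|/2$ such edges. The number of nonzero terms is therefore at least
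$$(6b-|S|)+3|S|/2\ge 6b.$$
If there are exactly $6b$ terms, then $S$ is empty and each column of $G$ is a single term. ∎

In the next lemma, the inner dimension does not depend on the number $n$ of columns of $Y$. Different gadgets for simulating unknown entries in nonnegative factorizations appear in [13].

**Lemma 8.** Let $A\ge0$, $B$, $C$ be integer matrices of sizes $p\times a$, $p\times b$, $a\times n$, and let $\Lambda,K$ be positive integers. One can construct in polynomial time an integer matrix $M$ of size $(2a+9b+p)\times(a+6b+n)$ such that $\operatorname{rk}_+(M)\le a+6b$ if and only if the following system is feasible:
$$X\in[-\Lambda,\Lambda]^{a\times b},\quad Y\in[0,K]^{b\times n},\quad AX\ge B,\quad XY\le C. \tag{3}$$

*Proof.* Let $F=[2\Lambda J,0,0,\Lambda J,0,0]$, with six blocks of size $a\times b$, and set
$$M_0=\begin{pmatrix}I_a&F&C+b\Lambda KJ\\0&G&KJ\end{pmatrix}.$$

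**Step 1: the factorizations of $M_0$.** Consider a nonnegative factorization $M_0=W_0H$ of inner dimension $a+6b$. For $i\le a$, column $i$ of $M_0$ is the unit vector $e_i$. Hence some column of $W_0$ is a positive multiple of $e_i$.

These $a$ terms vanish on the block $G$, so Lemma 7 applies to the remaining $6b$ terms. After normalization,
$$W_0=\begin{pmatrix}I&V\\0&G\end{pmatrix},\qquad
H=\begin{pmatrix}I&F-V&Z\\0&I&\widehat Y\end{pmatrix}.$$
Here the lower-left block of $H$ vanishes because it is nonnegative, its product with $G$ is zero, and $G$ has no zero column.

Matrices of this form are a nonnegative factorization of $M_0$ exactly when three conditions hold.

1. $0\le V\le F$. That is, $V=[V_1,0,0,V_4,0,0]$ with $0\le V_1\le2\Lambda J$ and $0\le V_4\le\Lambda J$.
2. $\widehat Y\ge0$ and $G\widehat Y=KJ$. That is, the six row blocks of $\widehat Y$ are $Y,Y,Y,KJ-Y,KJ-Y,KJ-Y$ for some $Y\in[0,K]^{b\times n}$.
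3. $Z=C+b\Lambda KJ-V_1Y-V_4(KJ-Y)\ge0$.

**Step 2: additional rows.** Subtract the row block of $G$ for the edge $\{1,4\}$ from the blocks for $\{2,4\}$ and $\{1,5\}$. This gives $\{0,\pm1\}$-matrices $R_1,R_2$ with
$$R_1G=[-I,I,0,0,0,0],\qquad R_2G=[0,0,0,-I,I,0].$$
Put $B'=\max(B+\Lambda AJ,0)$ and define
$$Q=\begin{pmatrix}A&B'R_1\\I_a&\Lambda JR_2\end{pmatrix},\qquad M=\begin{pmatrix}M_0\\QM_0\end{pmatrix}.$$
Every $H$ from Step 1 has full row rank. So a factorization of $M_0$ extends uniquely to one of $M$, by appending to $W_0$ the rows
$$QW_0=\left(\begin{array}{c|cccccc}A&AV_1-B'&B'&0&AV_4&0&0\\I&V_1&0&0&V_4-\Lambda J&\Lambda J&0\end{array}\right).$$
These rows are nonnegative exactly when $V_4=\Lambda J$ and $AV_1\ge B'$.

Write $V_1=X+\Lambda J$, so that $X$ ranges over $[-\Lambda,\Lambda]^{a\times b}$. Since $AV_1\ge0$, the condition $AV_1\ge B'$ is equivalent to $AX\ge B$. With $V_4=\Lambda J$, condition 3 becomes $Z=C-XY\ge0$. This is system (3). ∎

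We use Lemma 8 through the following problem. A *table system* has an unknown $\sigma\times\sigma$ matrix $T$, subject to $0\le T\le\overline T$, and $n$ *tests*. Test $\nu$ has its own unknown vector $y_\nu\in[0,K]^b$, whose first $2\sigma$ coordinates form two vectors $u_\nu,v_\nu\in\mathbb R^\sigma$. The test requires
$$u_\nu=Tv_\nu,\qquad Dy_\nu\le d_\nu.$$
The data $\overline T\ge0$, $K$, $D$ and $d_\nu$ are integral. The matrix $D$ has $e$ rows and is the same for all tests.

**Lemma 9.** Feasibility of a table system reduces in polynomial time to deciding $\operatorname{rk}_+(M)\le r'$, where $r'=O(b+e)$ and $M$ has $O(b+e+n)$ rows and columns.

*Proof.* Form the following matrices, each with $b$ columns:
$$X_T=\begin{pmatrix}[-I,\ T,\ 0]\\ [I,\ -T,\ 0]\\D\end{pmatrix},\qquad
X_{\min}=\begin{pmatrix}[-I,\ 0,\ 0]\\ [I,\ -\overline T,\ 0]\\D\end{pmatrix}.$$
Let $C$ have columns $(0,0,d_\nu)$ and let $Y$ have columns $y_\nu$. The tests say exactly that $X_TY\le C$.

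Use system (3) with the following constraints on $X$: we require $X\ge X_{\min}$, and that the sum of the first two row blocks of $X$ be nonnegative. These have the form $AX\ge B$, where $A\ge0$ has $3\sigma+e$ rows. Choose $\Lambda\ge1$ to bound the absolute values of the entries of $D$ and $\overline T$.

A solution of the table system gives the solution $(X_T,Y)$ of (3).

Conversely, let $(X,Y)$ solve (3). Let $X^+$ and $X^-$ be the blocks of $X$ in the positions of $T$ and $-T$. They satisfy $X^+\ge0$, $X^-\ge-\overline T$ and $X^++X^-\ge0$. Put $T=\max(0,-X^-)$. Then
$$0\le T\le\overline T,\qquad T\le X^+,\qquad -T\le X^-.$$
Hence $X_T\le X$. Since $Y\ge0$, we get $X_TY\le XY\le C$. Now apply Lemma 8. ∎

### 4.2 A scaffold with exponentially many points

Polygons with exponentially many vertices can have small linear descriptions with auxiliary variables, as shown by Ben-Tal and Nemirovski [2]. We need a version that exposes the bits of the chosen vertex. It uses McCormick's inequalities for a product [10].

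**Lemma 10.** Let $\rho_t=(3^t-1)/2$. For $\beta,\mu\in\mathbb R^s$, indexed by $t=0,\dots,s-1$, write $\xi_t=\sum_{h<t}3^h\beta_h$. Consider the linear constraints
$$\begin{gathered}
0\le\beta_t\le1,\qquad \mu_t\ge0,\qquad \mu_t\ge\xi_t-\rho_t(1-\beta_t),\\
x=\sum_t3^t\beta_t,\qquad z=\sum_t(9^t\beta_t+2\cdot3^t\mu_t).
\end{gathered}\tag{4}$$
Every solution satisfies
$$z-x^2\ge\sum_t3^t\beta_t(1-\beta_t).$$
In particular, $z=x^2$ forces $\beta\in\{0,1\}^s$. Conversely, every $\beta\in\{0,1\}^s$ extends to a solution with $z=x^2$, by taking $\mu_t=\beta_t\xi_t$.

*Proof.* Telescoping gives
$$x^2=\sum_t(\xi_{t+1}^2-\xi_t^2)=\sum_t(9^t\beta_t^2+2\cdot3^t\beta_t\xi_t).$$
Averaging the two lower bounds on $\mu_t$ with weights $1-\beta_t$ and $\beta_t$ gives
$$\mu_t\ge\beta_t\xi_t-\rho_t\beta_t(1-\beta_t).$$
Therefore
$$z-x^2\ge\sum_t(9^t-2\cdot3^t\rho_t)\beta_t(1-\beta_t)=\sum_t3^t\beta_t(1-\beta_t).$$
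For Boolean $\beta$, the choice $\mu_t=\beta_t\xi_t$ is feasible because $0\le\xi_t\le\rho_t$. The telescoping identity then gives $z=x^2$. ∎

### 4.3 Encoding Subset Sum

**Proposition 11.** There is an absolute constant $c_0$ with the following property. Given integers $s\ge1$ and $1\le k\le s^2$, and a Subset Sum instance with at most $ks$ nonnegative integers, one can construct an integer matrix $M$ and a number $r'\le c_0s$ such that $\operatorname{rk}_+(M)\le r'$ if and only if the instance has a solution. The matrix has at most $c_0(s+k)$ rows and columns. The construction takes time polynomial in $s$ and the length of the instance.

*Proof.* Let $\tau$ be the target. Pad the instance with zeros to have $ks$ numbers. Choose a set $\Omega$ of $k$ cells in an $s\times s$ grid, and give each cell $\omega\in\Omega$ its own $s$ numbers $a_{\omega,0},\dots,a_{\omega,s-1}$. Put
$$K=9^s+\sum_{\omega,t}a_{\omega,t}.$$

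**Unknowns.** We build a table system with $\sigma=3s$. Choose $\overline T$ so that $T=\operatorname{diag}(T^{(1)},T^{(2)},T^{(3)})$, where each $s\times s$ block has entries in $[0,K]$ on $\Omega$ and vanishes elsewhere.

Each test has $b=9s+3$ private variables, all in $[0,K]$:
$$u^{(h)},v^{(h)}\in\mathbb R^s\ \ (h=1,2,3),\qquad \beta,\mu,g\in\mathbb R^s,\qquad x,z,w\in\mathbb R.$$
They satisfy $u^{(h)}=T^{(h)}v^{(h)}$.

Let $\omega=(i,j)$, let $\alpha$ be the constant $1$ or the variable $x$, and let $\gamma$ be one of $x,z,w$. The *lookup* $\gamma=T^{(h)}_\omega\alpha$ is imposed by the linear constraints
$$v^{(h)}=\alpha e_j,\qquad u^{(h)}_i=\gamma.$$
A test can perform one lookup in each of the three blocks.

**Tests.** There are $2k+1$ tests.

1. For each $\omega\in\Omega$, a *copy test* performs the lookups $x=T^{(1)}_\omega\cdot1$ and $x=T^{(2)}_\omega\cdot1$.

2. For each $\omega\in\Omega$, a *digit test* performs the lookups
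$$x=T^{(1)}_\omega\cdot1,\qquad z=T^{(2)}_\omega\cdot x,\qquad w=T^{(3)}_\omega\cdot1.$$
It also imposes (4) and
$$g_t\le a_{\omega,t},\qquad a_{\omega,t}-K\le g_t-K\beta_t\le0,\qquad w=\sum_tg_t. \tag{5}$$

3. One *sum test* imposes $v^{(3)}=\mathbf1$ and $\sum_iu^{(3)}_i=\tau$.

All these constraints take their left-hand sides from one list of $O(s)$ linear forms. The lookups need only the forms $v^{(h)}_j$, $v^{(h)}_j-x$ and $u^{(h)}_i-\gamma$. The constraints (4) and (5) and the sum test need $O(s)$ more, because the numbers $a_{\omega,t}$ that distinguish the cells appear only on right-hand sides.

Let the rows of $D$ be these forms and their negatives. When a test does not use a row, set its right-hand side to $K$ times the row's $\ell_1$-norm, which makes it vacuous. We have obtained a table system with $b,e=O(s)$ and $n=2k+1$.

**Soundness.** Suppose the table system is feasible. The copy test gives $T^{(1)}_\omega=T^{(2)}_\omega$, so $z=x^2$ in the digit test for $\omega$. By Lemma 10, the vector $\beta$ in that test is Boolean.

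If $\beta_t=0$, then (5) and $g_t\ge0$ give $g_t=0$. If $\beta_t=1$, then (5) gives $g_t=a_{\omega,t}$. Thus $T^{(3)}_\omega$ is the sum of a subset of the numbers assigned to $\omega$. The sum test says that $\sum_{\omega\in\Omega}T^{(3)}_\omega=\tau$, so the union of these subsets solves the instance.

**Completeness.** Let $(\beta_{\omega,t})$ be the indicator vector of a solution. Set
$$T^{(1)}_\omega=T^{(2)}_\omega=\sum_t3^t\beta_{\omega,t},\qquad T^{(3)}_\omega=\sum_ta_{\omega,t}\beta_{\omega,t}.$$
In the digit test for $\omega$, take $\beta_t=\beta_{\omega,t}$, $\mu_t=\beta_t\xi_t$ and $g_t=a_{\omega,t}\beta_t$. In every test, choose $v,x,z,w$ as prescribed, set $u=Tv$, and set unused variables to zero.

All constraints hold. The entries of the first two blocks of $T$ are below $3^s$, and those of the third sum to at most $\sum a_{\omega,t}$. Hence all variables lie in $[0,K]$.

Lemma 9 completes the proof. ∎

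## 5. Proofs of the main results

**Padding.** Suppose a construction produces a matrix $M$ and a threshold $r'\le r$, where $M$ has at most $N/2$ rows and columns and $r_0\le r\le N/2$.

If $M$ has a negative entry, the source instance has no solution. In that case replace $(M,r')$ by $(\Gamma,5)$. The matrix $\Gamma$ has rank 5 and, by Lemma 7, nonnegative rank 6.

Now take $\operatorname{diag}(M,I_{r-r'})$ and add zero rows and columns to reach size $N\times N$. Rank is additive over diagonal blocks. So is nonnegative rank, because no nonnegative term can meet two blocks. We obtain an equivalent nonnegative instance with threshold $r$. If $M$ had rank $r'$, the new matrix has rank $r$.

**Proof of Theorem 2.** Apply Proposition 6 with
$$s=\lfloor(r-6)/9\rfloor,\qquad \ell=\lfloor(\log N)/180\rfloor.$$
For sufficiently large $r_0$ we have $s\ge r/10$ and $\ell\ge(\log N)/360$, since $N\ge r_0^4$. Thus $s^2\ell\ge\kappa r^2\log N$ for a suitable $\kappa$.

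The number of rows and columns is $O(s^32^{36\ell})=O(N^{3/4+1/5})$, which is at most $N/2$ when $r_0$ is large. The entries and the running time are $N^{O(1)}$. Pad the matrix. ∎

**Proof of Theorem 1.** Take $r_0\ge16$. If $r\le\log N$, then $r\le N^{1/4}$ and $E(N,r)\le2r^2\log N$. Theorem 2 applies after halving $\kappa$.

Otherwise $E(N,r)\le2\min\{Nr,r^3\}$. The standard reduction [5, §34.5.5] converts a formula with $v$ variables and $m$ clauses into an equivalent Subset Sum instance with at most $2(v+m)\le8m$ numbers of $O(m)$ bits each. Put
$$s=\lfloor r/(2c_0)\rfloor,\qquad k=\min\{s^2,\lfloor N/(4c_0)\rfloor\}.$$
For large $r_0$, the product $ks$ is at least a positive constant times $\min\{r^3,Nr\}$. So $8m\le ks$ when $\kappa$ is small enough.

Proposition 11 gives, in time $N^{O(1)}$, a threshold $r'\le r$ and a matrix with at most
$$c_0(s+k)\le r/2+N/4\le N/2$$
rows and columns. Pad the matrix. ∎

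**Proof of Corollary 3.** Put $\delta=\eta\kappa/32$, and suppose that an algorithm as in part 1 exists. Write $E_N=E(N,r(N))$. Then $E_N\to\infty$, and there is $N_0$ such that the hypotheses on $r(N)$ and the bound $E_{N+1}\le8E_N$ hold for all $N\ge N_0$.

Given a formula with a sufficiently large number $m$ of clauses, find the least $N\ge N_0$ with $\kappa E_N\ge m$. By minimality, $E_N\le8m/\kappa$. Apply Theorem 1 and run the assumed algorithm. The total time, including the search for $N$, is $O(2^{\delta E_N}N^{c'})$, where $c'$ depends only on $c$.

By the definition of $E$, either $N\le E_N$ or $\log N\le E_N/r_1^2$. Choose $r_1\ge r_0$ with $r_1^2\ge c'/\delta$. The total time is then at most
$$2^{2\delta E_N}m^{O(1)}\le2^{\eta m/2}m^{O(1)},$$
contradicting ETH.

Part 2 follows by the same argument, using Theorem 2 and $E_N=r(N)^2\log N$. ∎
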